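\documentclass[10pt,journal]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Xo}{\mathcal{X}^{\circ}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\eps}{\varepsilon}
\newcommand{\has}{\sqsupseteq}

\begin{document}
\title{Approximation Schemes for Bregman Clustering\\ and the Extremal Role of the Logarithmic Loss}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bregman clustering partitions data into $k$ groups so as to minimize the total divergence from the group means. For fixed $k$, approximation schemes have been known since 2008, but only when the divergence is comparable to a quadratic form. For the Kullback--Leibler (KL) divergence this excludes data with zero or small entries. We remove the restriction. For every Bregman divergence that is convex in its second argument, we give a $(1+\eps)$-approximation for arbitrary data in any dimension, in nearly linear time for fixed $k$ and $\eps$. For KL divergence the dependence on these parameters is $\exp(k^{O(1/\eps)})$. We show that this doubly exponential growth in $1/\eps$ is optimal, already for $k=3$, under the randomized exponential time hypothesis. We also show that the more singular power divergences, including the Itakura--Saito divergence, have no approximation scheme for $k=3$ unless $\mathrm{P}=\mathrm{NP}$. The algorithms rest on the principle that convexity forbids a Hessian from growing faster than that of the logarithmic loss.
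\end{abstract}

\section{Introduction}

\IEEEPARstart{M}{any} tasks in statistics and compression call for summarizing a large collection of distributions by a few representatives. Suppose, for instance, that many short messages are to be stored using only $k$ codebooks \cite{CM}. A message with empirical distribution $p$, coded with a codebook designed for $q$, wastes $D_{\mathrm{KL}}(p\|q)$ nats per symbol. The best design therefore solves the $k$-means problem with KL divergence in place of squared distance. Other loss functions lead to the same problem for other Bregman divergences \cite{Ban}.

For squared distance and fixed $k$, the optimum can be approximated within $1+\eps$ in linear time \cite{KSS}, because the mean of a few samples from a cluster is nearly as good as its true mean. For KL divergence this fails: a single symbol that is missing from the sample makes the cost infinite. Existing schemes accordingly assume that all probabilities lie in an interval bounded away from zero \cite{ABS,AB,JKS,LBK}, and their running times are exponential in the ratio of its endpoints. Sparse data, such as the messages above, violate the assumption. To our knowledge, it has remained open whether unrestricted KL clustering has an approximation scheme for any fixed $k\ge2$.

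We show that it does for every fixed $k$, and we determine the price of accuracy. Our starting point is the idea behind the universality theorem of Painsky and Wornell \cite{PW}. Convexity of a divergence in its second argument is a differential inequality for the Hessian of its generator. Integrating it shows that the Hessian grows toward the boundary no faster than it does for the logarithmic loss (log-loss). They use this to compare each such divergence with KL divergence. We apply it along every segment of the domain, and obtain a law of large numbers that holds for all these divergences at the rate $1/\log m$, where $m$ is the sample size. This rate is slow, but it does not depend on the data or the dimension.

The log-loss turns out to be extremal computationally as well. It forces a running time that is doubly exponential in $1/\eps$, and among the power divergences it marks the point beyond which no scheme exists.

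Section~\ref{s:rel} reviews earlier work, and Section~\ref{s:not} fixes notation. Section~\ref{s:main} presents the schemes, and Section~\ref{s:ineq} the inequalities behind them. Lower bounds appear in Section~\ref{s:low}, applications in Section~\ref{s:app}, and remaining questions in Section~\ref{s:conc}. The longer proofs are in the appendices.

\section{Related Work}
\label{s:rel}

Euclidean $k$-means schemes build on the sampling lemma of Inaba \textit{et al.}\ \cite{IKI}. Kumar \textit{et al.}\ \cite{KSS} combine it with a pruning step that exposes the clusters in order of decreasing size. The dependence on $k$ and $\eps$ is singly exponential; see \cite{KM} for recent lower bounds. Ding and Xu \cite{DX} and Bhattacharya \textit{et al.}\ \cite{BJK} let previously found centers stand in for pruned points, and thereby approximate the means of an arbitrary partition. The first stage of our algorithm follows these works.

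Ackermann \textit{et al.}\ \cite{ABS} extend the sampling approach to Bregman divergences that are within a bounded factor of a Mahalanobis distance. Their examples include the KL and Itakura--Saito divergences on domains that avoid the singularities. The later schemes and coresets of \cite{AB,JKS,LBK} retain this hypothesis.

For $n$ unrestricted distributions, Chaudhuri and McGregor \cite{CM} obtain an $O(\log n)$-approximation by using Hellinger distance as a surrogate. We know of no better published factor in unbounded dimension, even for $k=2$. When $k$ is part of the input, the problem is NP-hard \cite{ABSc} and APX-hard \cite{CL}. For entropy impurity, which adds a nonnegative constant to the objective, constant factors are known for $k=2$ \cite{LMP}, and $O(\log^2\min\{k,d\})$ is known in dimension $d$ \cite{CLM}.

On the analytic side, the bounds on weight functions in \cite{PW} have a precursor in Reid and Williamson \cite{RW}. The Hessian criterion for convexity in the second argument is due to Bauschke and Borwein \cite{BB}. Our symmetric surrogate is the Jensen difference of Burbea and Rao \cite{BR}. For KL divergence, Theorem~\ref{t:dom} is akin to the Hellinger bounds of Wong and Shen \cite{WS}, and the exponential sample size in Theorem~\ref{t:samp} parallels the substate theorem of Jain \textit{et al.}\ \cite{JRS}.

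\section{Notation and Definitions}
\label{s:not}

The data form a multiset $P\subset\mathbb{R}^d$ of $N$ elements, given as $n$ distinct points with multiplicities. Let $\cX$ be its convex hull and $\Xo$ the relative interior of $\cX$. Let $f$ be continuous and strictly convex on $\cX$, and three times continuously differentiable on $\Xo$. For $p\in\cX$ and $x\in\Xo$, its Bregman divergence is
\[
D(p\|x)\triangleq f(p)-f(x)-\langle\nabla f(x),p-x\rangle .
\]
We write $H(x)$ for the Hessian, and $\|v\|_x^2\triangleq v^{\mathrm T}H(x)v$.

A cluster $S\subseteq P$ with mean $c$ has
\[
\cost(S)\triangleq\sum_{p\in S}f(p)-|S|f(c).
\]
For every $x\in\Xo$ we have the identity \cite{Ban}
\begin{equation}
\sum_{p\in S}D(p\|x)=\cost(S)+|S|\,D(c\|x).
\label{e:pyth}
\end{equation}
The cost of a partition is the sum of the costs of its clusters, and $\OPT$ is the least cost of a partition into at most $k$ clusters. We assume $2\le k<n$, so that $\OPT>0$, and $0<\eps<1$.

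\begin{definition}
The divergence $D$ is \emph{admissible} if $D(p\|\cdot)$ is convex on $\Xo$ for every $p\in\cX$.
\end{definition}

Separability is not required. A useful separable family consists of the \emph{power divergences} on nonnegative data, for which $H(x)$ is diagonal with entries given by the weight function $w(s)=s^{\beta-2}$. The second derivative of one coordinate of $D(p\|\cdot)$ is $s^{\beta-3}((\beta-1)s+(2-\beta)p)$, so these are admissible for $1\le\beta\le2$. KL divergence is the case $\beta=1$. Table~\ref{tab} summarizes our results for this family.

\begin{table}[t]
\caption{Dependence of the Running Time on $\eps$ for $k=3$}
\label{tab}
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|l|c|l|}
\hline
Divergence & $w(s)$ & Dependence on $\eps$\\
\hline\hline
Quadratic & $1$ & $\exp(\mathrm{poly}(1/\eps))$ \cite{KSS}\\
Power, $1<\beta<2$ & $s^{\beta-2}$ & at most $\exp((3/\eps)^{O(1/\eps)})$\\
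KL & $1/s$ & $\exp(2^{\Theta(1/\eps)})$, under ETH\\
Power, $0<\beta<1$ & $s^{\beta-2}$ & no scheme unless $\mathrm P=\mathrm{NP}$\\
Itakura--Saito & $1/s^2$ & no scheme unless $\mathrm P=\mathrm{NP}$\\
\hline
\end{tabular}
\end{table}

The \emph{Jensen difference}
\[
J(p,q)\triangleq f(p)+f(q)-2f\bigl((p+q)/2\bigr)
\]
is symmetric and continuous on $\cX\times\cX$, and positive for $p\ne q$. Applying \eqref{e:pyth} to $\{p,q\}$ gives
\begin{equation}
J(p,q)\le D(p\|x)+D(q\|x),\qquad x\in\Xo,
\label{e:JD}
\end{equation}
and in particular $J(p,x)\le D(p\|x)$. Jensen's inequality for the points $(p+c)/2$ gives
\begin{equation}
\sum_{p\in S}J(p,c)\le\cost(S).
\label{e:Jcost}
\end{equation}

For $0<t\le1$ we write $x\has t\cdot q$ if $x=tq+(1-t)z$ for some $z\in\cX$. This holds whenever $x$ and $q$ are convex combinations of the same points of $\cX$, and each coefficient in $x$ is at least $t$ times the one in $q$.

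We write $a\lesssim b$ if $a\le Cb$ for a universal constant $C$. An \emph{operation} is an arithmetic operation on numbers or $d$-vectors, a random draw, or an evaluation of $f$ or $\nabla f$. Finally, $\ell\triangleq1+\log_2N$.

\section{Approximation Schemes for Admissible Divergences}
\label{s:main}

The following theorem is proved in Appendix~\ref{a:main}.

\begin{theorem}
\label{t:main}
For every admissible divergence and every data set, a partition of cost at most $(1+\eps)\OPT$ can be found with probability at least $0.99$ in
\[
n\,\ell^{\,k+2}\exp\bigl((k/\eps)^{O(1/\eps)}\bigr)
\]
operations. The implied constant is universal.
\end{theorem}

Since $(\ln N)^j\le(j/\theta)^jN^{\theta}$ for every $\theta>0$, the running time is nearly linear when $N$ is polynomial in $n$, with an exponent that does not depend on $k$ or $\eps$. For KL divergence a second round of sampling gives a sharper bound, proved in Appendix~\ref{a:kl}.

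\begin{theorem}
\label{t:kl}
For KL divergence and arbitrary probability vectors, the same guarantee can be achieved in $n\,\ell^{\,k^2}\exp(k^{O(1/\eps)})$ operations.
\end{theorem}

The algorithm of Theorem~\ref{t:main} repeats the procedure below. Let $C_0$ be a large universal constant, let $K=\lceil(C_0k/\eps)^3\rceil$, and let $m$ be the least power of two with $m\ge K^{C_0/\eps}$. The procedure uses an estimate $V$ of the cost.
\begin{enumerate}
\item Choose $\tilde N_1,\dots,\tilde N_k$ independently and uniformly among the powers of two in $[1,N]$.
\item Let $a_1$ be the mean of $m$ independent uniform elements of $P$. For $j=2,\dots,k$, let $R_j$ consist of the $\min\{N,4K\tilde N_j\}$ elements $p$ with the largest values of $\min_{i<j}J(p,a_i)$. Let $a_j$ be the mean of $m$ independent draws, each of which is uniform on $R_j$ with probability $1/2$ and uniform on $a_1,\dots,a_{j-1}$ otherwise. We call the $a_j$ \emph{anchors}.
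\item Put $\Delta(p)=\min_iJ(p,a_i)$ and $\Phi=\sum_{p\in P}\Delta(p)>0$. Define a distribution $\sigma$ on the elements and anchors by $\sigma(p)=\Delta(p)/(2\Phi)$ and $\sigma(a_i)=1/(2k)$. With $r_j=V/\tilde N_j$, return the centers
\begin{equation}
x_j=a_j+\frac1K\sum_u\frac{\sigma(u)\,r_j}{r_j+J(u,a_j)}\,(u-a_j).
\label{e:center}
\end{equation}
\end{enumerate}

The anchors approximate the cluster means in the sense of $J$, but their cost under $D$ may be infinite. Step 3 repairs this by mixing in all the data, with distant points discounted. Every data point has positive $\sigma$-mass or coincides with an anchor, so $x_j\in\Xo$. The procedure works for any target partition, optimal or not.

\begin{theorem}
\label{t:run}
Fix a partition $S_1,\dots,S_k$ into nonempty clusters with cost $\Gamma$, and let $\Gamma\le V\le2\Gamma$. With probability at least $\frac12\ell^{-k}(8K)^{-km}$, the centers returned satisfy, after relabeling,
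\begin{equation}
\sum_{j=1}^k\sum_{p\in S_j}D(p\|x_j)\le(1+\eps)\,\Gamma .
\label{e:serve}
\end{equation}
\end{theorem}

The proof is also in Appendix~\ref{a:main}.

\section{Dimension-Free Bregman Divergence Inequalities}
\label{s:ineq}

Throughout this section $D$ is admissible. We begin with a matrix form of the weight function bound of \cite{PW}.

\begin{lemma}
\label{l:hess}
If $q\in\Xo$ and $x\has t\cdot q$, then $H(x)\preceq H(q)/t$.
\end{lemma}
\begin{IEEEproof}
Write $x=z+t(q-z)$ with $z\in\cX$. The points $x_s=z+s(q-z)$ lie in $\Xo$ for $0<s\le1$. The Hessian of $D(z\|\cdot)$ at $x_s$ is
\[
H(x_s)+\nabla^3f(x_s)[x_s-z]=\frac{\mathrm d}{\mathrm ds}\bigl(sH(x_s)\bigr),
\]
and it is positive semidefinite. Integrate from $t$ to $1$.
\end{IEEEproof}

As a consequence, $J$ behaves much like a squared distance. The next lemma is proved in Appendix~\ref{a:J}.

\begin{lemma}
\label{l:J}
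Let all points below lie in $\cX$.
\begin{enumerate}
\item[(a)] If $y\in\Xo$ and $y\has t\cdot\frac{p+q}2$, then $\|p-q\|_y^2\le8J(p,q)/t$.
\item[(b)] $J$ is convex in each argument.
\item[(c)] $J(p,q)\le12\bigl(J(p,u)+J(u,q)\bigr)$.
\item[(d)] Let $\tilde p_1,\dots,\tilde p_l$ be obtained from $p_1,\dots,p_l$ by replacing some terms with members of a set of at most $k$ points. Then
\[
J\Bigl(\frac1l\sum_ip_i,\frac1l\sum_i\tilde p_i\Bigr)\le\frac{4k}l\sum_iJ(p_i,\tilde p_i).
\]
\end{enumerate}
\end{lemma}

Part (b) yields our substitute for the sampling lemma of \cite{IKI}.

\begin{theorem}
\label{t:samp}
Let $S$ have mean $c$, and let $b_m$ be the mean of $m$ independent uniform elements of $S$, where $m$ is a power of two. Then
\[
\E\,J(b_m,c)\le\frac{2}{1+\log_2m}\cdot\frac{\cost(S)}{|S|}.
\]
\end{theorem}
\begin{IEEEproof}
Put $g(l)=\E f(b_l)-f(c)\ge0$, so that $g(1)=\cost(S)/|S|$. Let $b_l'$ be an independent copy of $b_l$. Since $\E b_l'=c$, Lemma~\ref{l:J}(b) gives
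\[
\E J(b_l,c)\le\E J(b_l,b_l')=2\bigl(g(l)-g(2l)\bigr).
\]
It also gives $\E J(b_{2l},c)\le\E J(b_l,c)$. Now sum over $l=1,2,4,\dots,m$.
\end{IEEEproof}

The log-loss attains this rate. If $S$ consists of $2m$ vertices of the simplex, then $\cost(S)/|S|=\ln(2m)$, while the unsampled coordinates alone give $J(b_m,c)\ge\frac12\ln2$.

It remains to pass from $J$ back to $D$. This costs a logarithmic factor, provided that the center contains good approximations of the mean with weights that are not too small. The proof is in Appendix~\ref{a:dom}.

\begin{theorem}
\label{t:dom}
Let $c\in\cX$, $x\in\Xo$, $0<\kappa\le1$ and $A\ge0$. Suppose that for every $\omega\in(0,1]$ there is $c^\omega\in\cX$ with
\[
x\has\kappa\omega\cdot c^\omega\quad\text{and}\quad J(c,c^\omega)\le\omega A .
\]
Then for every $\omega_0\in(0,1]$,
\[
D(c\|x)\lesssim J(c,x)\ln\frac{\mathrm e}{\kappa\omega_0}+\omega_0A .
\]
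In particular, $x\has\kappa\cdot c$ implies $D(c\|x)\lesssim J(c,x)\ln(\mathrm e/\kappa)$.
\end{theorem}

\section{Extremal Properties of the Logarithmic Loss}
\label{s:low}

The randomized exponential time hypothesis (ETH) states that, for some $c>0$, no bounded-error algorithm decides 3-SAT on $v$ variables in time $2^{cv}$. The following is proved in Appendix~\ref{a:hard}.

\begin{theorem}
\label{t:hard}
Let $k=3$, and let $N$ and $d$ be polynomial in $n$.
\begin{enumerate}
\item[(a)] Under ETH, there is $c>0$ such that no randomized algorithm approximates KL clustering within $1+\eps$, for all $\eps$, in time $\exp(2^{c/\eps})\,\mathrm{poly}(n)$.
\item[(b)] For each $\beta\in[0,1)$ there is $\eps_\beta>0$ such that clustering under the power divergence with parameter $\beta$ is NP-hard to approximate within $1+\eps_\beta$.
\end{enumerate}
\end{theorem}

Part (a) matches Theorem~\ref{t:kl} up to the constant in the top exponent. Part (b) shows that admissibility cannot be dropped from Theorem~\ref{t:main}. Thus the restriction on the domain in \cite{ABS} can be removed for KL divergence, but not for the Itakura--Saito divergence.

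The base $k$ in the top exponent is unavoidable for procedures that, like ours, must serve an arbitrary partition. This bound is unconditional.

\begin{theorem}
\label{t:list}
Let $k\ge2$ and $\eps\le1/10$. There is a KL instance with $N\ge k^{1/(2\eps)}$, and a family of partitions of equal cost, such that any tuple of centers satisfies \eqref{e:serve} for at most a fraction $k^{-N/4}$ of the family.
\end{theorem}
\begin{IEEEproof}
Let $b=\lfloor k^{1/(2\eps)}\rfloor\ge32$, and let $P$ be the $N=kb$ vertices of a simplex. Consider the labelings $z\colon[N]\to[k]$ with all classes of size $b$. Each has cost $N\ln b$. They form the largest of at most $(\mathrm e(b+1))^k\le k^{N/4}$ type classes, so there are at least $k^{3N/4}$ of them.

Condition \eqref{e:serve} implies $\prod_tx_{z(t)}(t)\ge b^{-N}k^{-N/2}$. The sum of this product over all $z$ is $\prod_t\sum_jx_j(t)\le b^{-N}$, by the arithmetic-geometric mean inequality. Hence at most $k^{N/2}$ labelings satisfy \eqref{e:serve}.
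\end{IEEEproof}

For $k\ge1/\eps$, the form $\exp(-k^{\Theta(1/\eps)})$ of the success probability in Theorem~\ref{t:run} is therefore optimal.

\section{Example Applications}
\label{s:app}

\subsection{Splitting Criteria for Decision Trees}

Suppose that a nominal attribute takes $n$ values, and that value $i$ has a vector $v_i$ of class counts with total $|v_i|$. Represent it by $|v_i|$ copies of $v_i/|v_i|$. The entropy impurity of a $k$-way split then equals its KL cost plus a nonnegative constant. Our algorithms keep identical points together, so Theorem~\ref{t:kl} gives an approximation scheme for minimum entropy impurity for each fixed $k$ and any number of classes. For fixed $k$ this improves the constant factors of \cite{LMP,CLM}.

\subsection{Channel Output Quantization}

Given a rational joint law of $(X,Y)$, let the data be the posteriors of $X$, with multiplicities proportional to the probabilities of $Y$. A quantizer $Z$ of $Y$ has KL cost $N\,(I(X;Y)-I(X;Z))$. Efficient exact algorithms are known for binary $X$ \cite{KY}. For a fixed number of levels and any input alphabet, Theorem~\ref{t:kl} minimizes the lost information within $1+\eps$ in polynomial time.

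\subsection{Clustering of Quantum States}

The generator $f(\rho)=\operatorname{tr}\rho\ln\rho$ yields the quantum relative entropy. All states in $\Xo$ have the same support, so $f$ is smooth there, and admissibility follows from the operator concavity of the logarithm. Theorem~\ref{t:main} thus merges an ensemble into $k$ states while losing nearly the least possible Holevo information, with no assumption on ranks or eigenvalues.

\section{Discussion and Conclusions}
\label{s:conc}

Convexity in the second argument suffices for Bregman clustering to have an approximation scheme for each fixed $k$. The log-loss, whose Hessian grows as fast as convexity permits, requires time doubly exponential in $1/\eps$ under ETH, and we attain this bound.

Three finer questions remain. Theorem~\ref{t:hard} does not cover $k=2$. The joint dependence on $k$ and $\eps$ is shown to be optimal only in the sense of Theorem~\ref{t:list}. Lastly, for general admissible divergences our top exponent exceeds the one for KL divergence by a factor of up to $O(\log(1/\eps))$.

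\appendices

\section{Proof of Lemma~\ref{l:J}}
\label{a:J}

Suppose first that $\mu=(p+q)/2\in\Xo$, and put $h(s)=\|p-q\|^2_{q+s(p-q)}$ for $0<s<1$. Then
\[
J(p,q)=\int_0^1\min\{s,1-s\}\,h(s)\,\mathrm ds .
\]
By Lemma~\ref{l:hess}, $sh(s)$ is nondecreasing and $(1-s)h(s)$ is nonincreasing. Hence
\begin{equation}
\tfrac12h(\tfrac12)\le h(s),\qquad\min\{s,1-s\}\,h(s)\le\tfrac12h(\tfrac12),
\label{e:h}
\end{equation}
and therefore
\begin{equation}
\tfrac18\|p-q\|_\mu^2\le J(p,q)\le\tfrac12\|p-q\|_\mu^2 .
\label{e:JQ}
\end{equation}

Part (a) follows from \eqref{e:JQ} and Lemma~\ref{l:hess} when $\mu\in\Xo$. In general, shrink $p$ and $q$ toward $y$ by a common factor. This preserves the hypothesis and moves $\mu$ into $\Xo$, and we let the factor tend to one. For the other parts, continuity of $J$ allows us to assume that all points lie in $\Xo$.

For (b), the Hessian of $J(\cdot,q)$ at $p$ is $H(p)-\frac12H(\mu)$. It is positive semidefinite because $\mu\has\frac12\cdot p$.

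For (c), let $z=(p+q+u)/3$. Lemma~\ref{l:hess} gives
\[
D(p\|z)=\int_0^1(1-s)\|p-z\|^2_{z+s(p-z)}\,\mathrm ds\le\|p-z\|_z^2 .
\]
Since $p-z=\frac23(p-u)+\frac13(u-q)$, the right side is at most $\frac23\|p-u\|_z^2+\frac13\|q-u\|_z^2$. Adding the corresponding bound for $q$ and using \eqref{e:JD}, we get
\[
J(p,q)\le\|p-u\|_z^2+\|q-u\|_z^2 .
\]
Apply (a) with $t=2/3$ to both terms.

For (d), let $\pi_a$ be the fraction of terms replaced by $a$, and let $b_a$ be their mean. The two means in the statement differ by $\sum_a\pi_a(b_a-a)$, and their midpoint $y$ satisfies $y\has\pi_a\cdot(b_a+a)/2$. By \eqref{e:JQ}, Cauchy--Schwarz and (a), their Jensen difference is at most
\[
\frac k2\sum_a\pi_a^2\|b_a-a\|_y^2\le4k\sum_a\pi_aJ(b_a,a).
\]
Part (b) completes the proof.\hfill\IEEEQED

\section{Proof of Theorem~\ref{t:dom}}
\label{a:dom}

Let $y_s=(1-s)x+sc$ and $h(s)=\|c-x\|_{y_s}^2$, so that $D(c\|x)=\int_0^1(1-s)h(s)\,\mathrm ds$. Put $s_0=\kappa\omega_0^2/2$. By \eqref{e:h} and \eqref{e:JQ}, $s(1-s)h(s)\le4J(c,x)$. The range $s\ge s_0$ thus contributes at most $4J(c,x)\ln(1/s_0)$.

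For $s<s_0$, define $\omega<\omega_0$ by $s=\kappa\omega^2/2$, and let $u=c^\omega$. Write $x=\kappa\omega u+(1-\kappa\omega)z$. In $y_s$, the point $c$ has weight $s$ and the point $u$ has weight $(1-s)\kappa\omega\ge s$. Hence $y_s\has2s\cdot(c+u)/2$. Expanding one of the two terms in $x=(x+x)/2$ shows that $x\has\kappa\omega\cdot(u+x)/2$, so $y_s\has\frac12\kappa\omega\cdot(u+x)/2$. Lemma~\ref{l:J}(a) and (c) now give
\begin{align*}
sh(s)&\le2s\|c-u\|_{y_s}^2+2s\|u-x\|_{y_s}^2\\
&\le8J(c,u)+16\,\omega J(u,x)\lesssim\omega\bigl(A+J(c,x)\bigr).
\end{align*}
Since $\int_0^{s_0}\omega\,\mathrm ds/s=2\omega_0$, the bound follows. For the last assertion take $c^\omega=c$, $A=0$ and $\omega_0=1$.\hfill\IEEEQED

\section{Proofs of Theorems~\ref{t:run} and~\ref{t:main}}
\label{a:main}

Let $S_j$ have size $N_j$ and mean $c_j$, labeled so that $N_1\ge\dots\ge N_k$. With probability $\ell^{-k}$, Step 1 gives $N_j/2<\tilde N_j\le N_j$ for all $j$, and we condition on this. Put
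\[
E=\sum_jN_jJ(a_j,c_j).
\]
By Lemma~\ref{l:J}(c) and \eqref{e:Jcost},
\begin{equation}
\sum_j\sum_{p\in S_j}J(p,a_j)\le12(\Gamma+E).
\label{e:anch}
\end{equation}

\subsection{The Anchors}

We compare Step 2 with an ideal experiment. In it, each draw for $a_j$ is a uniform element of $S_j$, which for $j\ge2$ is replaced by its nearest earlier anchor if it lies outside $R_j$. Let $b_j$ be the mean of the $m$ elements before replacement.

In Step 2, each element of $R_j$ has probability at least $1/(8KN_j)$, and each earlier anchor has probability at least $1/(2k)$. For $j=1$, each element has probability $1/N\ge1/(kN_1)$. Given the past, every outcome of a draw is thus at least $1/(8K)$ times as likely as in the ideal experiment. It follows that every event is at least $(8K)^{-km}$ times as likely.

Now consider the ideal experiment. If $R_j\ne P$, then $|R_j|\ge2KN_j$. At most $kN_j$ elements belong to $S_j,\dots,S_k$, so at least $KN_j$ elements of $R_j$ belong to earlier clusters. By \eqref{e:anch} and the definition of $R_j$, each $p\notin R_j$ satisfies
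\[
\min_{i<j}J(p,a_i)\le\frac{12(\Gamma+E)}{KN_j}.
\]
Lemma~\ref{l:J}(d) gives $N_jJ(a_j,b_j)\le48k(\Gamma+E)/K$. This is trivially true when $j=1$ or $R_j=P$. By Lemma~\ref{l:J}(c),
\[
E\le12\sum_jN_jJ(b_j,c_j)+\frac{576k^2}K(\Gamma+E).
\]
The sum has expectation at most $2\Gamma/\log_2m$, by Theorem~\ref{t:samp}. For large $C_0$, Markov's inequality shows that with probability at least $1/2$,
\begin{equation}
E\lesssim\Bigl(\frac1{\ln m}+\frac{k^2}K\Bigr)\Gamma\quad\text{and}\quad E\le\Gamma .
\label{e:good}
\end{equation}
So Steps 1 and 2 produce correct sizes and \eqref{e:good} with the probability stated in Theorem~\ref{t:run}. We show that \eqref{e:serve} then holds.

\subsection{The Centers}

Fix $j$ and write $r=r_j$, so that $\Gamma\le N_jr\le4\Gamma$. By \eqref{e:anch},
\begin{equation}
\Phi\le24\Gamma\le24N_jr,\qquad\frac1{N_j}\sum_{p\in S_j}J(p,a_j)\le24r .
\label{e:avg}
\end{equation}
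Convexity of $J(\cdot,a_j)$ and \eqref{e:center} give $J(x_j,a_j)\le r/K$. Hence
\begin{equation}
J(c_j,x_j)\le12\bigl(J(c_j,a_j)+r/K\bigr).
\label{e:cx}
\end{equation}

We next verify the hypothesis of Theorem~\ref{t:dom}. Given $\omega\in(0,1]$, call $p\in S_j$ \emph{hidden} if $\Delta(p)<\omega(r+J(p,a_j))$. Let $c^\omega$ be the mean of $S_j$ after each hidden element is replaced by its nearest anchor. Lemma~\ref{l:J}(d) and \eqref{e:avg} give
\[
J(c_j,c^\omega)\le100\,k\,\omega r .
\]

An element that is not hidden has coefficient $1/N_j$ in $c^\omega$. Its coefficient in $x_j$ is at least $\omega r/(2\Phi K)\ge\omega/(48KN_j)$.

The coefficient of $a_i$ in $c^\omega$ is at most the fraction $\pi_i$ of elements of $S_j$ whose nearest anchor is $a_i$. For such an element $p$, Lemma~\ref{l:J}(c) gives $J(a_i,a_j)\le24J(p,a_j)$. By \eqref{e:avg},
\[
\pi_i\bigl(r+J(a_i,a_j)\bigr)\le577\,r ,
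\]
so the coefficient of $a_i$ in $x_j$ is at least $\pi_i/(1154kK)$.

Thus $x_j\has\kappa\omega\cdot c^\omega$ with $\kappa=1/(1154kK)$. Apply Theorem~\ref{t:dom} with $A=100kr$ and $\omega_0=1/K$, and use \eqref{e:cx}:
\[
D(c_j\|x_j)\lesssim\Bigl(J(c_j,a_j)+\frac rK\Bigr)\ln K+\frac{kr}K .
\]
Multiplying by $N_j$, summing, and using \eqref{e:good}, we obtain
\[
\sum_jN_jD(c_j\|x_j)\lesssim\Bigl(\frac{\ln K}{\ln m}+\frac{k^2\ln K}K\Bigr)\Gamma\lesssim\frac{\eps\,\Gamma}{C_0}.
\]
For large $C_0$, \eqref{e:pyth} gives \eqref{e:serve}. This proves Theorem~\ref{t:run}.

\subsection{Estimating the Cost}

For Theorem~\ref{t:main}, take an optimal partition. Its $k$ clusters may be assumed nonempty, since splitting a cluster does not increase the cost. We claim that $\OPT\lesssim\ell\,\Phi$ for any anchors.

Let $Q$ be the set of elements whose nearest anchor is $a$, and let $b$ be its mean. If $x\in\Xo$ and $x\has\frac12\cdot b$, then $x\has\frac1{2N}\cdot p$ for all $p\in Q$. By \eqref{e:pyth} and Theorem~\ref{t:dom}, $\cost(Q)\lesssim\ell\sum_{p\in Q}J(p,x)$. Let $x\to b$. Lemma~\ref{l:J}(b) and (c) give $\sum_QJ(p,b)\le24\sum_QJ(p,a)$, and summing over anchors proves the claim.

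On the event \eqref{e:good} we also have $\OPT\ge\Phi/24$. The estimate $V$ is needed only after $\Phi$ is known. We may therefore set $V=2^i\Phi$ for a uniform integer $|i|\le C_0\ell$, and then $\OPT\le V\le2\OPT$ with probability $\Omega(1/\ell)$.

Repeat the procedure $O(\ell^{k+1}(8K)^{km})$ times and keep the centers that minimize $\sum_p\min_jD(p\|x_j)$. With probability $0.999$ this sum is at most $(1+\eps)\OPT$. By \eqref{e:pyth}, it bounds the cost of the partition that sends each point to its best center. One run takes $O(k(n+m)\ell)$ operations, and $km\ln(8K)=(k/\eps)^{O(1/\eps)}$.\hfill\IEEEQED

\section{Proof of Theorem~\ref{t:kl}}
\label{a:kl}

Discard the coordinates on which all data vanish. Extend KL divergence to nonnegative vectors by
\[
D(u\|v)=\sum_t\bigl(u_t\ln(u_t/v_t)-u_t+v_t\bigr),
\]
and write $|u|=\sum_tu_t$ and $\|u\|_v^2=\sum_tu_t^2/v_t$. Identity \eqref{e:pyth} holds for all positive $x$. Both $D(u\|v)$ and $\|u\|_v^2$ are jointly convex and homogeneous of degree one, and $D(u\|v)\le\|u-v\|_v^2$.

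Appendix~\ref{a:main}, with accuracy $1/2$, supplies centers $y_1,\dots,y_k\in\Xo$. Let $y(p)$ be the best of them for $p$, and put $\phi(p)=D(p\|y(p))$ and $\Psi=\sum_p\phi(p)$. We may assume $\OPT\le\Psi\le2\OPT$.

Let $L=\lceil k^{C_1/\eps}\rceil$ for a large constant $C_1$. Truncate each point coordinatewise to $p^\circ=\min\{p,Ly(p)\}$, and let $e=\sum_{p\in P}(p-p^\circ)$ be the total excess. A coordinate with $u_t\ge Lv_t$ contributes at least $u_t(\ln L-1)$ to $D(u\|v)$, so
\begin{equation}
|e|\le\Psi/(\ln L-1).
\label{e:exc}
\end{equation}
The weight function $1/s$ is at least $1/(Lv_t)$ on $(0,Lv_t]$, so
\begin{equation}
\frac1{2L}\|p^\circ-y(p)\|^2_{y(p)}\le D(p^\circ\|y(p))\le\phi(p).
\label{e:body}
\end{equation}

\subsection{The Candidates}

Let $S_1,\dots,S_k$ be optimal, and let $N_{ji}$ count the elements of $S_j$ whose best center is $y_i$. Put $\theta=L^{-2}$ and $M=L^4$. Draw $X_1,\dots,X_M$ independently from the distribution $\phi/\Psi$ on $P$. The algorithm enumerates the labels of these draws, and numbers $\tilde N_{ji}$ that are zero or powers of $1+\theta$. We analyze the choice with the correct labels and with $N_{ji}\le\tilde N_{ji}\le(1+\theta)N_{ji}$.

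Fix $j$. Let $\tilde N_j=\sum_i\tilde N_{ji}$ and $\tilde\pi_i=\tilde N_{ji}/\tilde N_j$. Define
\begin{align*}
W&=\frac1M\sum_{l\colon X_l\in S_j}\frac{\Psi}{\phi(X_l)}\bigl(X_l^\circ-y(X_l)\bigr),\\
\tilde Y&=\sum_i\tilde\pi_iy_i,\qquad Z=\tilde Y+W/\tilde N_j,\\
v&=\max\{Z,\tilde Y/L\},\qquad x_j=v+e/(k\tilde N_j).
\end{align*}

\subsection{The Truncated Mean}

Put $r=\Psi/N_j$ and $\pi_i=N_{ji}/N_j$, and omit the indices with $\pi_i=0$. Let $B$ and $Y=\sum_i\pi_iy_i$ be the means over $S_j$ of $p^\circ$ and $y(p)$. Then $\E W=N_j(B-Y)$ and $|\tilde\pi_i-\pi_i|\le\theta\pi_i$. In particular $Y/2\le\tilde Y\le2Y$. Joint convexity and \eqref{e:body} give
\begin{equation}
D(B\|Y)\le r,\qquad\|B-Y\|_Y^2\le2Lr .
\label{e:BY}
\end{equation}
We bound the three terms of
\[
Z-B=\frac{W-\E W}{\tilde N_j}+\Bigl(\frac{N_j}{\tilde N_j}-1\Bigr)(B-Y)+(\tilde Y-Y).
\]
Since $Y\ge\pi_iy_i$, \eqref{e:body} gives
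\[
\E\|W-\E W\|_Y^2\le\frac\Psi M\sum_iN_{ji}\frac{2L}{\pi_i}\le\frac{2Lk}M\,N_j^2r .
\]
The second term has squared norm at most $2\theta^2Lr$.

For the third, Lemma~\ref{l:J}(c), \eqref{e:JD} and \eqref{e:Jcost} give $\sum_i\pi_iJ(y_i,c_j)\le24r$. Parts (b) and (c) then give $\sum_i\pi_iJ(y_i,Y)\lesssim r$. We have $\tilde Y-Y=\sum_i(\tilde\pi_i-\pi_i)(y_i-Y)$ and $Y\has\pi_i\cdot(y_i+Y)/2$. By part (a),
\[
\|\tilde Y-Y\|_Y^2\le8k\theta^2\sum_i\pi_iJ(y_i,Y)\lesssim k\theta^2r .
\]
Altogether, $\E\|Z-B\|_Y^2\lesssim kr/L^3$.

Let $B'=\max\{B,\tilde Y/L\}$. In each coordinate, $v$ is at least as close to $B'$ as $Z$ is to $B$. Since $v\ge\tilde Y/L$,
\[
D(B\|v)\le\|B-v\|_v^2\le4L\|Z-B\|_Y^2+\frac2L\sum_{t\colon B_t<\tilde Y_t/L}\tilde Y_t .
\]
The coordinates in the last sum have $B_t\le Y_t/2$, so the sum is $\lesssim D(B\|Y)\le r$, by \eqref{e:BY}. As $k\le L$, we conclude that $\E D(B\|v)\lesssim r/L$.

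\subsection{The Excess}

We have $0\le c_j-B\le e/N_j\le2k\cdot e/(k\tilde N_j)$. Subadditivity of $D$ gives
\[
D(c_j\|x_j)\le D(B\|v)+|c_j-B|\ln(2k)+\frac{|e|}{kN_j}.
\]
The quantities $N_j|c_j-B|$ sum over $j$ to $|e|$. By \eqref{e:exc} and $k/\eps\le k^{2/\eps}$,
\[
\E\sum_jN_jD(c_j\|x_j)\lesssim\Bigl(\frac kL+\frac{\ln k}{\ln L}\Bigr)\Psi\lesssim\frac{\eps\,\OPT}{C_1}.
\]
For large $C_1$, Markov's inequality and \eqref{e:pyth} show that with probability $0.999$ some candidate has $\sum_p\min_jD(p\|x_j)\le(1+\eps)\OPT$. There are $k^M\,O(\ell/\theta)^{k^2}=\ell^{\,k^2}\exp(k^{O(1/\eps)})$ candidates, and we return the partition induced by the best one. Since $k+2\le k^2$, the first stage also fits in the stated time.\hfill\IEEEQED

\section{Proof of Theorem~\ref{t:hard}}
\label{a:hard}

Let $G$ be a multigraph with $g$ edges and three terminals, and let $\mu$ be the least number of edges whose removal separates the terminals from one another. There is $\eta>0$ for which it is NP-hard to estimate $\mu$ within $\eta g$. Indeed, Dahlhaus \textit{et al.}\ \cite{Dah} replace each edge of a Max-Cut instance by a gadget of constant size, so that $\mu$ is a fixed multiple of the number of original edges minus the maximum cut. That cut contains at least half of the edges, and it is NP-hard to approximate within some constant factor \cite{ALMSS}.

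\subsection{The Instance}

Delete isolated nonterminal vertices. Take three copies of $G$, and identify terminal $i$ of copy $l$ with a new terminal $T_{i+l\bmod3}$. Attach $\lambda g$ loops to each new terminal, where $\lambda\ge99$ is a constant integer, and put $\rho=1/(1+\lambda)$. The resulting graph has $d=3g/\rho$ edges and $N=2d$ half-edges.

For a vertex $v$, let $p_v$ be the distribution of the edge containing a uniformly random half-edge at $v$. The data contain one copy of $p_v$ for each half-edge at $v$.

The perspective of $f$ is convex, so the cost is concave in the numbers of copies sent to each cluster. Some optimal partition is therefore a labeling of the vertices. For a labeling, let $\pi_i$ be the fraction of half-edges with label $i$, and let $Nb_i$ be the number of edges with exactly one end labeled $i$. The sum of the points in cluster $i$ has $Nb_i$ coordinates equal to $1$, has $N(\pi_i-b_i)/2$ coordinates equal to $2$, and is zero elsewhere. We use three facts.
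\begin{enumerate}
\item[(F1)] If the terminals have distinct labels, then $\pi_i\ge(1-\rho)/3$ for all $i$, and $\sum_ib_i\ge6\mu/N=\rho\mu/g$.
\item[(F2)] Using an optimal cut of $G$ in each copy, with labels shifted cyclically, gives $\pi_i=1/3$ for all $i$ and $\sum_ib_i=\rho\mu/g$.
\item[(F3)] If two terminals share a label, then some $\pi_i\le\rho$.
\end{enumerate}

\subsection{KL Divergence}

For $f(p)=\sum_tp_t\ln p_t$, a labeling satisfies
\[
\frac{\cost}N=\gamma+\sum_i\pi_i\ln\pi_i+\ln2\sum_ib_i ,
\]
where $\gamma$ is computable and does not depend on the labeling. In case (F3) the entropy of $\pi$ is below $0.75$, so such a labeling is worse than that of (F2). By (F1) and (F2),
\[
\OPT/N=\gamma-\ln3+(\rho\ln2)\,\mu/g .
\]
Also $\OPT\le N\ln d$. A $(1+\eps)$-approximation with $\eps=\eta\rho/(2\ln d)$ therefore determines $\mu$ within $\eta g$.

Starting from 3-SAT on $v$ variables, we have $d=v^{O(1)}$. For small enough $c$ this gives $2^{c/\eps}\le\sqrt v$, so the stated running time would contradict ETH. This proves (a).

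\subsection{Power Divergences}

For $0\le\beta<1$, let $a=2^{\beta-1}$ and
\[
F_\beta=a\sum_i\pi_i^{2-\beta}+(1-a)\sum_i\pi_i^{1-\beta}b_i\le1 .
\]
For $\beta>0$, the generator is a positive multiple of $f(p)=-\sum_tp_t^\beta$. For this $f$, direct substitution gives $\cost/N^{2-\beta}=F_\beta-\gamma$, where $\gamma\ge0$ is computable and does not depend on the labeling.

For $\beta=0$ we have $f(p)=-\sum_t\ln p_t$, and we add $2^{-N}$ to every coordinate of every point. Each coordinate of a point or a cluster mean then equals $2^{-N}$ or lies in $[1/N,2]$. Counting the coordinates of each kind gives
\[
\frac{\cost}{N^3\ln2}=F_0-\gamma+O\Bigl(\frac{\ln N}N\Bigr),
\]
again with $\gamma\ge0$. In both cases a $(1+\eps)$-approximation determines $\min F_\beta$ within $\eps+o(1)$.

By strict convexity, in case (F3) the sum $\sum_i\pi_i^{2-\beta}$ exceeds its minimum $3^{\beta-1}$ by at least a positive constant that depends only on $\beta$. For small $\rho$, such a labeling is worse than that of (F2). Facts (F1) and (F2) then give
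\[
(1-\rho)\frac\mu g\le\frac{3^{1-\beta}\min F_\beta-a}{(1-a)\rho}\le\frac\mu g .
\]
Choose the constant $\rho$ so that also $\rho\le\eta/2$. Then a sufficiently small constant $\eps_\beta$ determines $\mu$ within $\eta g$, which proves (b).\hfill\IEEEQED

\end{document}
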